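\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Logarithmic shift and corners of the Wulff shape]{Bistable fronts in two dimensional anisotropic media: logarithmic shift and corners of the Wulff shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how compactly supported solutions of bistable equations spread in the plane when the medium is anisotropic, either because it is periodic or because the dispersal kernel has no symmetry. To leading order the invaded region is $t\cW$, where the Wulff shape $\cW$ may have corners. We find a necessary and sufficient condition on the planar speeds for the front to stay within $O(\ln t)$ of $t\,\partial\cW$. Under this condition we locate the whole front, corners included, up to a bounded error. The shift is $\gamma\ln t$ at a smooth point of $\partial\cW$, with $\gamma$ given by a cell problem. It doubles at the two extreme normals of a corner and triples at the corner itself, where the limit profiles are convex fronts with logarithmically curved arms. When the condition fails, the shift is at least of order $t^{1/3}$. Examples show that all these cases occur.

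\bigskip
\noindent{\bf Key words:} Bistable equation, periodic media, nonlocal diffusion, Wulff shape, logarithmic shift.

\smallskip
\noindent{\bf AMS subject classification:} 35K57, 35B40, 35C07, 35R09.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Du and Ni \cite{DN} considered a radially symmetric population in $\R^N$ which disperses with a kernel $J(|x|)$, grows by a Fisher-KPP law, and occupies a ball whose radius $h(t)$ obeys a free boundary condition. For compactly supported $J$ and $N\ge2$ they proved that $h(t)$ lags behind the one dimensional semi-wave by an amount of exact order $\ln t$. Their argument rests on an expansion. Near a sphere of large radius $r$, the dispersal operator is the one dimensional operator with the marginal kernel $J_*$, plus an explicit term of order $r^{-1}$, plus $O(r^{-2})$. The one dimensional wave, with a slowly varying shift and amplitude, then yields upper and lower solutions, and the term of order $r^{-1}$ adds up to a logarithm. For the bistable equation $u_t=\Delta u+f(u)$ this effect of curvature goes back to Uchiyama \cite{U}, who placed the front at $|x|=ct-\frac{N-1}{c}\ln t+O(1)$.

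Here we apply this idea to a problem without rotational symmetry, namely
\begin{equation}\label{eq}
\begin{cases}
u_t=\cD u+f(x,u),& t>0,\ x\in\R^2,\\
u(0,x)=u_0(x),& x\in\R^2,
\end{cases}
\end{equation}
where $u_0$ is continuous with compact support, $0\le u_0\le1$, and
\[
\cD u=\tr\big(A(x)D^2u\big)+q(x)\cdot\nabla u+d\int_{\R^2}J(y)\big[u(x-y)-u(x)\big]\rd y .
\]
The kernel $J$ is continuous, nonnegative and compactly supported, with $J(0)>0$ and $\int J=1$. It need not have any symmetry. We write $e=e_\theta=(\cos\theta,\sin\theta)$ and $e^\perp={\rm d}e_\theta/{\rm d}\theta$, and ``periodic'' means $\Z^2$-periodic in $x$. The following assumptions hold throughout.
\begin{itemize}
\item[{\bf (D):}] Either {\bf (D1)} $A$ and $q$ are smooth and periodic, $A$ is symmetric positive definite, and $d\ge0$; or {\bf (D2)} $A=0$, $q=0$, $d>0$ and $f=f(u)$.
\item[{\bf (f):}] $f$ is smooth and periodic, $f(x,0)=f(x,1)=0$, $f_u(x,0)<0$ and $f_u(x,1)<0$.
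\item[{\bf (F):}] For every $\theta$ there is a front $u=\Phi(x\cdot e_\theta-c(\theta)t,x,\theta)$ with $c(\theta)>0$. Here $\Phi(z,x,\theta)$ is periodic in $x$ (independent of $x$ in case (D2)), $\Phi_z<0$, $\Phi(-\infty,\cdot,\theta)=1$ and $\Phi(+\infty,\cdot,\theta)=0$.
\end{itemize}
Thus \eqref{eq} includes reaction-diffusion-advection equations in periodic media and the nonlocal Allen-Cahn equation. Condition {\bf (F)} is the usual way of saying that $1$ invades $0$ in all directions; see \cite{X,Du,BFRW,Ch} for the existence of fronts. We say that {\it spreading happens} if $u\to1$ locally uniformly. This is so when $u_0=1$ on a large disc (Remark \ref{rmk}).

The leading order of the spreading is given by the Wulff shape
\[
\cW:=\{x\in\R^2:\ x\cdot e_\theta\le c(\theta)\ \mbox{ for all }\theta\}:
\]
the region where $u$ is close to $1$ is $t\cW+o(t)$. We refer to \cite{R1,R2,GHR2} for periodic media and to \cite{GLL} for nonlocal diffusion. The appearance of the profiles $\Phi$ in the solution, along sequences of times and points, is studied in \cite{GHR1}. For Fisher-KPP reactions $\cW$ is smooth, and the next term is logarithmic \cite{Ga,Sh}. For bistable reactions $\cW$ can have corners, as Giletti and Rossi \cite{GR} deduced from a result of Ding and Giletti \cite{DG}. This raises two questions. Is the term $o(t)$ always logarithmic? What does the solution do at a corner? To our knowledge both have been open, and we answer them in the plane.

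We begin with the law of motion of a slightly curved front.

\begin{proposition}\label{prop}
The speed $c(\theta)$ is smooth. The function $b(\theta)$ defined by the cell problem \eqref{cell} below is smooth and positive.
\end{proposition}

A front with normal $e_\theta$ and small curvature $\kappa$ moves with normal velocity close to $c(\theta)-b(\theta)\kappa$; Lemma \ref{lem-comp} is the precise statement. Let $\sigma(\theta):=\max_{x\in\cW}x\cdot e_\theta$ and
\[
g:=c-\sigma\ge0,\qquad \Theta:=\{\theta:\ g(\theta)=0\},\qquad \rho:=c+c''.
\]
We call the components of the complement of $\Theta$ {\it gaps}. One always has $\rho\ge0$ on $\Theta$. The threshold condition for a logarithmic shift is
\begin{itemize}
\item[{\bf (W):}] $\rho>0$ on $\Theta$, and $\Theta$ has no isolated point.
\end{itemize}
Under {\bf (W)} there are finitely many gaps, one for each corner of $\cW$ (Lemma \ref{lem-W}). We put
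\[
\gamma(\theta):=b(\theta)/\rho(\theta)\quad\mbox{for }\theta\in\Theta .
\]
To a corner $w$ with gap $(\theta_1,\theta_2)$ we attach the vector $\ba\in\R^2$ determined by
\begin{equation}\label{a}
\ba\cdot e_{\theta_1}=3\gamma(\theta_1),\qquad \ba\cdot e_{\theta_2}=3\gamma(\theta_2).
\end{equation}
With $|\theta-\theta_*|$ denoting distance on the circle, let
\[
\Lambda_0(t,\theta):=2\sum_{\theta_*\in\partial\Theta}\gamma(\theta_*)\ln\big(|\theta-\theta_*|+t^{-1/2}\big),
\]
\begin{equation}\label{Lambda}
\Lambda(t,\theta):=\begin{cases}
\gamma(\theta)\ln t-\Lambda_0(t,\theta)&\mbox{if }\theta\in\Theta,\\
(\ba\cdot e_\theta)\ln t+\Lambda_0(t,\theta)&\mbox{if $\theta$ is in the gap of the corner $w$}.
\end{cases}
\end{equation}

\begin{theorem}[\underline{Logarithmic shift}]\label{th1}
Suppose that {\bf (W)} holds and spreading happens. There are convex bodies $\Omega_t$, whose support functions equal $t\sigma(\theta)-\Lambda(t,\theta)+O(1)$ uniformly in $\theta$, and constants $C,\alpha>0$, such that
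\[
|u(t,x)-{\bf 1}_{\Omega_t}(x)|\le Ce^{-\alpha\dist(x,\partial\Omega_t)}\quad\mbox{for all $x\in\R^2$ and all large $t$}.
\]
In particular, for fixed $\theta$ and $\lambda\in(0,1)$,
\begin{equation}\label{123}
\max_{u(t,x)\ge\lambda}x\cdot e_\theta=O(1)+\begin{cases}
c(\theta)t-\gamma(\theta)\ln t&\mbox{if }\theta\in\Theta\setminus\partial\Theta,\\
c(\theta)t-2\gamma(\theta)\ln t&\mbox{if }\theta\in\partial\Theta,\\
(tw-\ba\ln t)\cdot e_\theta&\mbox{if $\theta$ is in the gap of $w$}.
\end{cases}
\end{equation}
\end{theorem}

For $u_t=\Delta u+f(u)$ we have $b=1$ and $\gamma=1/c$, which is Uchiyama's value. The main content of the theorem concerns the corners. The tip of the front is at $tw-\ba\ln t+O(1)$. By \eqref{a}, its shift in each of the two normal directions is three times the one obtained by continuing the adjacent smooth arc.

To describe the solution near the tip, set
\[
Z_w(y):=\sup_{\theta_1<\theta<\theta_2}\big\{y\cdot e_\theta+2\gamma(\theta_1)\ln(\theta-\theta_1)+2\gamma(\theta_2)\ln(\theta_2-\theta)\big\}.
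\]
The set $\{Z_w\le0\}$ is convex, and its boundary has two arms, on which $y\cdot e_{\theta_i}=2\gamma(\theta_i)\ln|y|+O(1)$. Let $\mathbb G=\R^2$ if the medium is homogeneous (that is, $A,q,f$ do not depend on $x$), and $\mathbb G=\Z^2$ otherwise.

\begin{theorem}[\underline{Profiles at a corner}]\label{th2}
In the setting of Theorem \ref{th1}, assume also $\max_{[0,1]}f'<d$ in case {\rm (D2)}. Let $w$ be a corner, let $t_n\to\infty$, and let $x_n\in\mathbb G$ satisfy $x_n=t_nw-\ba\ln t_n+O(1)$. Then a subsequence of $u(t+t_n,x+x_n)$ converges locally uniformly to an entire solution $U$. Every such limit satisfies
\begin{equation}\label{U}
U(t,x)\le Ce^{-\alpha Z_w(x-tw)},\qquad 1-U(t,x)\le Ce^{\alpha Z_w(x-tw)},
\end{equation}
and $U(t+s,x+k)\ge U(t,x)$ whenever $k\in\mathbb G$ and $k\cdot e_{\theta_i}\le s\,c(\theta_i)$ for $i=1,2$. In particular, in a homogeneous medium $U$ is a travelling front: $U(t,x)=U(0,x-tw)$.
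\end{theorem}

The V-shaped fronts of \cite{HMR,NT}, and their periodic counterparts in \cite{GLLW}, have straight asymptotes, with the retreating state on the convex side. Here the invading state is on the convex side and there are no asymptotes. Nearly flat corners in anisotropic media were obtained by a bifurcation method in \cite{HaS}.

\begin{theorem}[\underline{Algebraic shift}]\label{th3}
If {\bf (W)} fails, then there are $w\in\partial\cW$ and $\eta>0$ such that every solution of \eqref{eq} satisfies
\[
\sup\big\{u(t,x):\ |x-tw|\le\eta t^{1/3}\big\}\to0\quad\mbox{as }t\to\infty .
\]
\end{theorem}

Hence, when spreading happens, the Hausdorff distance between $\{u(t,\cdot)\ge1/2\}$ and $t\cW$ is $O(\ln t)$ if and only if {\bf (W)} holds.

\begin{theorem}[\underline{Examples}]\label{th4}
There are an operator $\cD u=\Delta u+d(J*u-u)$ and three cubic functions $f(u)$ satisfying {\bf (f)} and {\bf (F)} for which, respectively,
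{\rm (i)} {\bf (W)} holds and $\cW$ has no corner,
{\rm (ii)} {\bf (W)} holds and $\cW$ has exactly three corners,
{\rm (iii)} {\bf (W)} fails.
\end{theorem}

The main difficulty is that the curvature of the front is not uniformly small. It has order $1/t$ on the smooth arcs and order one at the tip, where the expansion behind \cite{DN} is of no use. In between, it takes all intermediate values. We first solve the law $c-b\kappa$ approximately, as if it were valid everywhere. We then move the resulting curve outwards by a large fixed distance to get a lower solution, and inwards to get an upper solution. The first operation rounds off the tip. The second makes the two arms cross before their curvature becomes large. In both cases only slightly curved arcs are used.

The following heuristic explains the factors $1,2,3$, but it is not part of the proofs. A nearly flat piece of the front is a graph $h(t,s)$ which, in a suitable frame, satisfies $h_t=bh_{ss}+\frac\rho2h_s^2$. So $e^{h/(2\gamma)}$ solves the heat equation. On a smooth arc it behaves like $t^{-1/2}e^{-s^2/(4bt)}$. A corner acts as an absorbing boundary, and this becomes $s\,t^{-3/2}e^{-s^2/(4bt)}$. The same picture underlies the treatment of Bramson's Fisher-KPP delay in \cite{HNRR}, with $s$ normal to the front instead of tangential. Logarithmic shifts of a related kind are known for characteristic shocks of Burgers type equations \cite{HeS}.

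Several tools are taken from earlier work. Trading a small additive term for a shift is due to Fife and McLeod \cite{FM}. Direction dependent profiles with a curvature corrector were used to derive geometric motions on finite macroscopic time intervals in \cite{BS,KS}. Differentiability of bistable pulsating fronts in the direction was proved by Guo \cite{Gu} for $u_t=\Delta u+f(x,u)$, and our sliding arguments follow \cite{BH}. We do not treat dimensions $N\ge3$, the convergence of the $O(1)$ terms, the uniqueness of $U$, or the exact order of the shift when {\bf (W)} fails.

Section 2 contains the proof of Proposition \ref{prop} and some facts on $\cW$. Section 3 turns moving curves into upper and lower solutions. Theorems \ref{th1} and \ref{th2} are proved in Section 4, Theorem \ref{th3} in Section 5, and Theorem \ref{th4} in Section 6.

\section{Some basic facts on the planar fronts and the Wulff shape}

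We extend $f$ smoothly to all $u\in\R$ and fix $\delta\in(0,1/4)$ and $\nu>0$ such that $f_u\le-2\nu$ for $|u|\le\delta$ and for $|u-1|\le\delta$. We fix $K_*\ge1$ with $J(y)=0$ for $|y|\ge K_*$, and we normalise the fronts by $\Phi(0,0,\theta)=1/2$. The symbol $\approx$ means that the ratio of two quantities lies between two positive constants.

We use the comparison principle, and the strong maximum principle in the following form: if $V\ge0$, $V_t\ge\cD V-CV$ and $V(t_1,x_1)=0$, then $V=0$ for $t\le t_1$. In case (D2) this follows from $J(0)>0$.

\begin{lemma}\label{lem-max}
Let $V$ have polynomial growth on $\R\times\R^2$ and satisfy $V_t\le\cD V-2\nu V$ wherever $V>0$. Then $V\le0$. In particular, let $u_1,u_2$ be entire solutions with values in $[0,1]$. If $u_1\le\delta$ or $u_2\ge1-\delta$ at each point where $u_1>u_2$, then $u_1\le u_2$.
\end{lemma}

\begin{proof}
For small $\alpha>0$ the function $E=\exp(\alpha\sqrt{1+t^2+|x|^2})$ satisfies $|E_t-\cD E|\le\nu E$. If $V$ is positive somewhere, then $V/E$ attains a positive maximum. At that point $V_t-\cD V\ge-\nu V$, a contradiction. For the last assertion take $V=u_1-u_2$.
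\end{proof}

\subsection{Dependence on the direction}

Let $\mathcal C=\R\times(\R^2/\Z^2)$ in case (D1) and $\mathcal C=\R$ in case (D2). With $\nabla_e:=\nabla_x+e\,\partial_z$, define on $\mathcal C$
\[
\cD_\theta\psi:=\tr(A\nabla_e^2\psi)+q\cdot\nabla_e\psi+d\int J(y)\big[\psi(z-y\cdot e,x-y)-\psi(z,x)\big]\rd y .
\]
In case (D2) this is the one dimensional operator whose kernel is the marginal of $J$ in the direction $e$, the analogue of $J_*$ in \cite{DN}. The profile satisfies
\begin{equation}\label{prof}
\cD_\theta\Phi+c\Phi_z+f(x,\Phi)=0,
\end{equation}
and so $L\Phi_z=0$, where $L:=\cD_\theta+c\,\partial_z+f_u(x,\Phi)$.

The substitution $z=x\cdot e-ct$ turns $\cD_\theta+c\,\partial_z$ into $\cD-\partial_t$, and it maps each half space $\{t\le t_1\}$ onto $\mathcal C$. Hence Lemma \ref{lem-max} and the strong maximum principle apply on $\mathcal C$. Since $c>0$, we also have interior estimates of all orders. These are Schauder estimates in case (D1), and in case (D2) they come from solving the equation for the $z$-derivative.

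Let $\|\psi\|_n:=\sup_{\mathcal C}(1+|z|)^n\sum_{j\le n}|D^j\psi|$, and let $\cE$ be the space where all these norms are finite. Bounded subsets of $\cE$ are precompact. Consider an operator $\tilde L=\cD_\theta+\tilde c\,\partial_z+a(z,x)$, where $\tilde c>0$, all derivatives of $a$ (and $a$ itself) are bounded, and $a\le-2\nu$ for $|z|\ge z_0$. For every $n$ there is $n'$ such that
\begin{equation}\label{est}
\|\psi\|_n\le C\Big(\|\tilde L\psi\|_{n'}+\max_{|z|\le z_0}|\psi|\Big)\quad\mbox{for bounded }\psi .
\end{equation}
Here $C$ depends on $n$, $z_0$ and the bounds for $\tilde c$, $1/\tilde c$ and $a$. Indeed, $E=(M^2+z^2)^{-n/2}$ satisfies $\tilde LE\le-\nu E$ for $|z|\ge z_0$ if $M$ is large. Lemma \ref{lem-max} then bounds $|\psi|$ by a multiple of $E$, and interior estimates bound the derivatives. In particular $\Phi_z\in\cE$. Since $\Phi_z<0$, there is also $B>0$ with
\begin{equation}\label{B}
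B|\Phi_z|-f_u(x,\Phi)\ge2\nu\quad\mbox{on }\mathcal C .
\end{equation}

\begin{lemma}\label{lem-lin}
Fix $\theta$ and $h\in\cE$.
\begin{itemize}
\item[(i)] There is a unique pair $(\psi,\beta)\in\cE\times\R$ with
\begin{equation}\label{lin}
L\psi+\beta\Phi_z=h,\qquad\psi(0,0)=0 .
\end{equation}
\item[(ii)] Let $L_j$ be operators as in \eqref{est}, with uniform bounds, whose directions, speeds and coefficients converge uniformly to those of $L$. Let $\varphi_j\to\Phi_z$ and $h_j\to h$ in $\cE$. If each $\psi_j$ is bounded, $L_j\psi_j+\beta_j\varphi_j=h_j$ and $\psi_j(0,0)=0$, then $(\psi_j,\beta_j)\to(\psi,\beta)$ in $\cE\times\R$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} Uniqueness. Let $h=0$. After a change of sign we may assume $\beta\le0$, so that $L\psi\le0$. Choose $k$ such that $V=\psi+k|\Phi_z|$ has minimum $0$ over $|z|\le z_0$. Then $V\ge0$ by Lemma \ref{lem-max}, and $V\equiv0$ by the strong maximum principle. From $\psi(0,0)=0$ we get $k=0$. Hence $\psi=0$ and $\beta=0$.

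{\bf Step 2.} A sequence as in (ii) converges to a solution of \eqref{lin}. Suppose that $N_j:=|\beta_j|+\max_{|z|\le z_0}|\psi_j|$ is unbounded. By \eqref{est}, a subsequence of $(\psi_j,\beta_j)/N_j$ converges to a nonzero solution with $h=0$, against Step 1. So $(\psi_j,\beta_j)$ is bounded in $\cE\times\R$. Its limit points solve \eqref{lin}, and there is only one by Step 1.

{\bf Step 3.} Existence. For $\lambda>0$, \eqref{B} gives $(L-\lambda)(1+B|\Phi_z|/\lambda)\le-2\nu$. Large positive and negative multiples of $1+B|\Phi_z|/\lambda$ are therefore upper and lower solutions of $(L-\lambda)V=h$, and monotone iteration gives a bounded solution. Write it as $V=\psi_\lambda-\beta_\lambda\Phi_z/\lambda$ with $\psi_\lambda(0,0)=0$. Then $(L-\lambda)\psi_\lambda+\beta_\lambda\Phi_z=h$, and Step 2 applies as $\lambda\to0$.
\end{proof}

\begin{lemma}\label{lem-smooth}
The speed $c$ is smooth, and $\theta\mapsto\Phi(\cdot,\cdot,\theta)-\Phi(\cdot,\cdot,0)$ is a smooth map into $\cE$. If $h\in\cE$ depends smoothly on $\theta$, so does the solution of \eqref{lin}.
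\end{lemma}

\begin{proof}
Fix $\theta_0$, and let $c_0$ and $\Phi_0$ be the corresponding speed and profile.

{\bf Step 1.} Continuity of $c$. We have $(\cD_\theta-\cD_{\theta_0})\Phi_0=O(|\theta-\theta_0|)$. Let $\epsilon=C|\theta-\theta_0|$ with $C$ large. By \eqref{B}, for $\theta$ near $\theta_0$ the functions
\[
\Phi_0\big(x\cdot e_\theta-c_0t\mp(B\epsilon t+s),x\big)\pm\epsilon
\]
are an upper and a lower solution. For large $s$ they enclose the front of direction $\theta$ at $t=0$. Hence $|c(\theta)-c_0|\le B\epsilon$.

{\bf Step 2.} Continuity of $\Phi$. Let $\theta_j\to\theta_0$, and shift the profiles in $z$ so that their maximum over $\{z=0\}$ is $\delta$. A subsequence converges locally to a solution $\tilde\Phi\not\equiv0$ of \eqref{prof} for $\theta_0$, with $\tilde\Phi\le\delta$ for $z\ge0$. Lemma \ref{lem-max} gives $\tilde\Phi\le\Phi_0(\cdot-s,\cdot)$ for large $s$. Take the least $s$ with this property. If the inequality were strict everywhere, it would persist for slightly smaller $s$ on any given compact set, and then everywhere by Lemma \ref{lem-max}. So the two functions touch, and therefore coincide. The convergence is uniform by monotonicity in $z$. Our normalisation now gives $\Phi(\cdot,\cdot,\theta_j)\to\Phi_0$ uniformly. By \eqref{est}, the $z$-derivatives converge in $\cE$.

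{\bf Step 3.} Smoothness. The difference $V=\Phi(\cdot,\cdot,\theta)-\Phi_0$ satisfies $V(0,0)=0$ and
\[
\big(\cD_\theta+c(\theta)\partial_z+a\big)V+(c(\theta)-c_0)\partial_z\Phi_0=-(\cD_\theta-\cD_{\theta_0})\Phi_0,
\]
where $a=\int_0^1f_u(x,\Phi_0+sV)\rd s$. Divide by $\theta-\theta_0$ and apply Lemma \ref{lem-lin}(ii). It follows that the derivative $(\Phi_\theta,c')$ exists in $\cE\times\R$ and solves \eqref{lin} with $h=-(\partial_\theta\cD_\theta)\Phi$. In the same way, Lemma \ref{lem-lin}(ii) applied to successive difference quotients shows that the solution of \eqref{lin} is $C^n$ in $\theta$ whenever $c$, $\Phi$ and $h$ are. The lemma follows by induction on $n\ge0$.
\end{proof}

From now on $B$ and $z_0$ are chosen independent of $\theta$.

\subsection{The curvature coefficient}

The first order effect of curvature on $\cD$ will be given by
\begin{align*}
G:={}&(e^\perp\cdot Ae^\perp)\Phi_z+2Ae^\perp\cdot\nabla_e\Phi_\theta+(q\cdot e^\perp)\Phi_\theta\\
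&+d\int J(y)\Big[\tfrac12(y\cdot e^\perp)^2\Phi_z-(y\cdot e^\perp)\Phi_\theta\Big](z-y\cdot e,x-y,\theta)\rd y .
\end{align*}
We define $(\Psi,b)\in\cE\times\R$ by the cell problem
\begin{equation}\label{cell}
L\Psi+G+c'\Phi_\theta=b\,\Phi_z,\qquad\Psi(0,0,\theta)=0 .
\end{equation}

\begin{proof}[{\bf Proof of Proposition \ref{prop}}]
By Lemmas \ref{lem-lin} and \ref{lem-smooth}, it only remains to show that $b>0$. Fix $\theta$ and work in the variables $(t,x)$. Let $z=x\cdot e-ct$ and $\zeta=x\cdot e^\perp-c't+\zeta_0$ with $\zeta_0$ constant, and let $\mathbb L=\cD-\partial_t+f_u(x,\Phi)$. Differentiating the family of fronts in $t$ and in $\theta$ gives $\mathbb L(\zeta\Phi_z+\Phi_\theta)=0$. Therefore $\mathbb L(\frac12\zeta^2\Phi_z+\zeta\Phi_\theta)$ does not depend on $\zeta_0$. At any given point we may choose $\zeta_0$ so that $\zeta=0$, and we find the value $G+c'\Phi_\theta$. Consequently
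\[
V:=\tfrac12\zeta^2|\Phi_z|-\zeta\Phi_\theta-\Psi\quad\mbox{satisfies}\quad\mathbb LV=b|\Phi_z| .
\]

Suppose $b\le0$. As a function of independent variables $\zeta\in\R$, $|z|\le z_0$ and $x$, the ratio $V/|\Phi_z|$ attains a minimum $k$. Choose $\zeta_0$ so that a minimum point corresponds to some $(t_1,x_1)$. By Lemma \ref{lem-max}, $V\ge k|\Phi_z|$ on $\R\times\R^2$. By the strong maximum principle, equality holds for $t=t_1$. This is impossible, because $V(t_1,\cdot)$ is unbounded on the line $z=0$.
\end{proof}

\subsection{The Wulff shape}

\begin{lemma}\label{lem-W}
{\rm (i)} For $\theta_0\in\Theta$ there is a unique $w\in\cW$ with $w\cdot e_{\theta_0}=c(\theta_0)$. The function $g_w:=c-w\cdot e\ge0$ satisfies $g_w=g_w'=0$ and $g_w''=\rho\ge0$ at $\theta_0$.

{\rm (ii)} Each gap is shorter than $\pi$, and on its closure $\sigma=w\cdot e$ for a corner $w$ of $\cW$.

{\rm (iii)} If {\bf (W)} holds, there are finitely many gaps, one for each corner, and their closures are disjoint. On the gaps, $g\approx\dist(\theta,\partial\Theta)^2$.
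\end{lemma}

\begin{proof}
(i) For any such $w$, the function $g_w$ has a minimum at $\theta_0$. This forces $w=ce+c'e^\perp$ at $\theta_0$. Also $g_w+g_w''=\rho$.

(ii) Let $\theta\notin\Theta$ and $\sigma(\theta)=w\cdot e_\theta$ with $w\in\cW$. The normal cone of $\cW$ at $w$ is generated by the directions where $g_w=0$. Its opening is less than $\pi$, because $0$ is interior to $\cW$. So $\theta$ lies strictly between two such directions. They belong to $\Theta$, and $\sigma=w\cdot e$ between them.

(iii) For a gap $(\theta_1,\theta_2)$ we have $0=g_w(\theta_2)=\int_{\theta_1}^{\theta_2}\rho(s)\sin(\theta_2-s)\rd s$. Thus
\begin{equation}\label{gap}
\mbox{every gap contains a point where }\rho\le0 .
\end{equation}
Under {\bf (W)} such points stay at a positive distance from $\Theta$, so there are finitely many gaps. A common endpoint of two gaps would be isolated in $\Theta$. By (i), so would be a point of $\Theta$ interior to the normal cone of a corner. The estimate for $g$ follows from (i).
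\end{proof}

\section{Curved fronts and a comparison principle}

Let $S(t,\theta)$ be smooth. We always use the notation
\[
R:=S+S_{\theta\theta},\qquad\kappa:=1/R,\qquad Y:=S_t-c(\theta).
\]
Where $R>0$, the curve $\theta\mapsto Se+S_\theta e^\perp$ has outer normal $e$, curvature $\kappa$ and normal velocity $S_t$. So the law $c-b\kappa$ reads $Y+b\kappa=0$. To a triple $(t,\theta,z)$ we attach the point
\begin{equation}\label{x}
x=(S+z)e+S_\theta e^\perp .
\end{equation}
A {\it tube} is a closed set $\cT$ of triples on which $t\ge t_0$, $R\ge4$ and $|z|\le R^{1/2}$. Through \eqref{x}, functions of $(t,x)$ are regarded as functions on $\cT$. The map $(t,\theta,z)\mapsto(t,x)$ need not be injective on $\cT$, but it is locally invertible. Differentiating $x\cdot e=S+z$ and $x\cdot e^\perp=S_\theta$ gives
\begin{equation}\label{coord}
\nabla z=e,\qquad z_t=-S_t,\qquad\nabla\theta=\frac{e^\perp}{R+z},\qquad\theta_t=-\frac{S_{t\theta}}{R+z}.
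\end{equation}
A point of $\cT$ is {\it inner} if the local inverse through it extends, with values in $\cT$, to a neighbourhood of $\{t\}\times\overline B_{K_*}(x)$ in $\R\times\R^2$.

A positive function $a(t,\theta)$ is {\it slowly varying} with constant $C_0$ if, on $\cT$,
\[
|a_t|\le C_0\kappa^{1/2}a,\qquad|a_\theta|\le C_0\kappa^{-1/2}a,\qquad|a_{\theta\theta}|\le C_0\kappa^{-1}a .
\]
Suppose that $\kappa$ is small and slowly varying, and that $Y$ and $Y_\theta$ are bounded. By \eqref{coord}, a bounded displacement of $(t,x)$ changes $z$ by $O(1)$, changes $\theta$ by $O(\kappa)$, and multiplies a slowly varying function by $1+O(\kappa^{1/2})$. This is how we shall recognise inner points.

Given $\epsilon(t,\theta)>0$ and a sign $\pm$, define on $\cT$
\[
v:=\Phi(z,x,\theta)+\kappa\Psi(z,x,\theta)\pm\epsilon .
\]
Since $0<\Phi<1$ and $\Phi_z,\Psi\in\cE$, we have for every $n$, uniformly as $\kappa\to0$,
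\begin{equation}\label{edge}
-o(\kappa)\le\Phi+\kappa\Psi\le1+o(\kappa),\qquad\big|\Phi+\kappa\Psi-{\bf 1}_{\{z<0\}}\big|\le C_n|z|^{-n}.
\end{equation}

\begin{lemma}[Comparison principle]\label{lem-comp}
For every $C_0$ there is $\iota>0$ with the following property. Suppose that $\kappa$ and $\epsilon$ are slowly varying with constant $C_0$, that $|Y|+|Y_\theta|\le C_0$, and that on $\cT$
\begin{equation}\label{cond}
\kappa+\epsilon\le\iota,\qquad\kappa\big(\kappa^{1/2}+|Y|+|Y_\theta|\big)\le\iota\epsilon,\qquad\pm(Y+b\kappa)\ge B\epsilon .
\end{equation}
Let $u$ solve the equation in \eqref{eq} for $t>t_0$, and let $t_1>t_0$. If $\pm(v-u)>0$ on $\cT\cap\{t<t_1\}$ and at all points of $\cT\cap\{t=t_1\}$ that are not inner, then $\pm(v-u)>0$ on all of $\cT\cap\{t=t_1\}$.
\end{lemma}

\begin{proof}
We compute at an inner point, regarding $v$ as a function of $(t,x)$. Since $|z|\le\kappa^{-1/2}$, we have $(R+z)^{-1}=\kappa+O(\kappa^{3/2})$. Also $R_\theta=O(\kappa^{-3/2})$. By \eqref{coord}, each of
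\[
\nabla\theta-\kappa e^\perp,\qquad D^2z-\kappa\,e^\perp\otimes e^\perp,\qquad D^2\theta,\qquad D^3z
\]
is therefore $O(\kappa^{3/2})$. For $|y|\le K_*$ it follows that
\begin{align*}
z(t,x-y)&=z-y\cdot e+\tfrac12\kappa(y\cdot e^\perp)^2+O(\kappa^{3/2}),\\
\theta(t,x-y)&=\theta-\kappa\,y\cdot e^\perp+O(\kappa^{3/2}).
\end{align*}
Moreover, if $a$ is slowly varying, then the first derivatives of $a(t,\theta(t,x))$ and its second $x$-derivatives are $O(\kappa^{1/2}a)$. Using square brackets for composite functions of $(t,x)$, we obtain
\begin{align*}
\partial_t[\Phi]&=-(c+Y)\Phi_z-\kappa c'\Phi_\theta+O(\kappa^{3/2}+\kappa|Y_\theta|),\\
\cD[\Phi]&=\cD_\theta\Phi+\kappa G+O(\kappa^{3/2}),\\
(\partial_t-\cD)[\kappa\Psi]&=-\kappa(c\Psi_z+\cD_\theta\Psi)+O(\kappa^{3/2}+\kappa|Y|),\\
(\partial_t-\cD)[\epsilon]&=O(\kappa^{1/2}\epsilon),\\
f(x,v)&=f(x,\Phi)+f_u(x,\Phi)(\kappa\Psi\pm\epsilon)+O(\kappa^2+\epsilon^2).
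\end{align*}
By \eqref{cond} all the errors are $O(\iota^{1/2}\epsilon)$. Now \eqref{prof}, \eqref{cell} and \eqref{B} give
\begin{align*}
\pm\big(v_t-\cD v-f(x,v)\big)&=\pm(Y+b\kappa)|\Phi_z|-\epsilon f_u(x,\Phi)+O(\iota^{1/2}\epsilon)\\
&\ge(2\nu-C\iota^{1/2})\epsilon>0
\end{align*}
if $\iota$ is small.

By continuity, $\pm(v-u)\ge0$ at the inner points with $t=t_1$, and hence on $\cT\cap\{t\le t_1\}$. If equality held at an inner point, we would have $\pm(v-u)_t\le0\le\pm\cD(v-u)$ there. This contradicts the last display.
\end{proof}

\section{Logarithmic shift}

In this section {\bf (W)} holds. For large $t$ put
\[
m:=g(\theta)+t^{-1},\qquad r:=\dist(\theta,\partial\Theta)+t^{-1/2}\quad(r:=1\mbox{ if }\partial\Theta=\emptyset).
\]
By Lemma \ref{lem-W}, $m\le Cr^2$ everywhere and $m\approx r^2$ on the gaps. We write $a=\cO(n)$ if
\[
|\partial_t^i\partial_\theta^ja|\le C_{ij}\,n\,t^{-i}r^{-j}\quad\mbox{for all }i,j\ge0 .
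\]
Such bounds can be multiplied. If $a=\cO(n)$ and $a\approx n$, then $1/a=\cO(1/n)$. We fix a smooth function $\chi:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

\subsection{An approximate solution of the law of motion}

\begin{lemma}\label{lem-S0}
There is a smooth function $S^0=t\sigma-\Lambda+O(1)$, defined for large $t$, such that
\begin{equation}\label{reg}
R\approx1/m,\qquad R=\cO(1/m),\qquad Y=\cO(m),
\end{equation}
\begin{equation}\label{res}
|Y+b\kappa|\le Cm\,t^{-1/3}\ln t .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} A self-similar profile. Let
\[
Q(\xi):=\tfrac12\big(\xi+\sqrt{\xi^2+8}\big),\qquad F:=\tfrac12Q^2+2\ln Q-2 .
\]
From $Q-2/Q=\xi$ we get
\begin{equation}\label{F}
F'=Q,\qquad\frac1{F''}=1+\frac2{Q^2}=\frac{\sqrt{\xi^2+8}}{Q},\qquad\frac{\xi F'}2-\frac{\xi^2}2-2=-\frac1{F''}.
\end{equation}
Furthermore
\begin{equation}\label{Fas}
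F(\xi)=\begin{cases}\frac12\xi^2+2\ln\xi+O(\xi^{-2})&\mbox{as }\xi\to+\infty,\\
-2\ln|\xi|+2\ln2-2+O(\xi^{-2})&\mbox{as }\xi\to-\infty.\end{cases}
\end{equation}
The remainders are convergent power series in $\xi^{-2}$, so they can be differentiated.

{\bf Step 2.} The layer at an endpoint of a gap. Let $\theta_*\in\partial\Theta$ and let $w$ be the corresponding corner. A subscript $*$ denotes the value at $\theta_*$. By Lemma \ref{lem-W}(i), there is a smooth coordinate $p(\theta)$ near $\theta_*$, negative on the side of the gap, with
\[
c-w\cdot e=\tfrac12\gamma_*p^2,\qquad\gamma_*p'(\theta_*)^2=\rho_* .
\]
For $|p|\le2t^{-1/3}$ define
\[
S^{\rm in}:=t\,w\cdot e+\gamma_*\big[F(\xi)-2\ln t\big],\qquad\xi:=p\sqrt t .
\]
Here $\sqrt{\xi^2+8}\approx r\sqrt t$, $tF''\approx1/m$ and $tF''=\cO(1/m)$. By \eqref{F} and \eqref{Fas},
\[
\sqrt t\,F'=\cO(r/m),\qquad F-2\ln t=\cO(r^2m^{-1}\ln t).
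\]
Therefore the quantities associated with $S^{\rm in}$ are
\begin{align*}
R&=\gamma_*\big[tp'^2F''+\sqrt t\,p''F'+F-2\ln t\big]=\rho_*tF''\,\big(1+\cO(r)\big),\\
Y&=\frac{\gamma_*}t\Big[\frac{\xi F'}2-\frac{\xi^2}2-2\Big]=-\frac{b_*}{\rho_*tF''}.
\end{align*}
As $r\le Ct^{-1/3}$, both \eqref{reg} and \eqref{res} hold for $S^{\rm in}$.

{\bf Step 3.} Away from the layers. We now work outside the sets $\{|p|<t^{-1/3}\}$, so that $r\ge t^{-1/3}/C$. On $\Theta$ let
\[
S^{\rm out}:=tc-\gamma\ln t+\ell(\theta),
\]
where $\ell$ is smooth in the interior of $\Theta$ and equals $2\gamma_*\ln p$ near each $\theta_*$. Then
\[
R=t\rho+\cO(\ln t+r^{-2})=t\rho\big(1+\cO(t^{-1/3})\big),\qquad Y=-b/(t\rho).
\]

On the gap of a corner $w$ let
\[
S^{\rm out}:=(tw-\ba\ln t)\cdot e+\ell(\theta),\qquad\mbox{where }\ \ell+\ell''=b/g .
\]
Near an endpoint $\theta_*$ we have $b/g=2\gamma_*(\theta-\theta_*)^{-2}+O(|\theta-\theta_*|^{-1})$. So every solution $\ell$ has the form
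\[
\ell=-2\gamma_*\ln|p|+k_*+O(|p\ln|p||),
\]
with the corresponding bounds for the derivatives. The two end normals are linearly independent. By adding a linear function of $e$ to $\ell$, we can thus arrange that $k_*=\gamma_*(2\ln2-2)$ at both ends. Since $g\ge t^{-2/3}/C$, we have
\[
R=b/g,\qquad Y=-g-t^{-1}\ba\cdot e=-g\big(1+\cO(t^{-1/3})\big).
\]
Hence \eqref{reg} and \eqref{res} hold for $S^{\rm out}$ in both cases.

{\bf Step 4.} Matching. For $t^{-1/3}\le|p|\le2t^{-1/3}$, \eqref{Fas} gives
\[
S^{\rm in}=\cO(t^{-1/3})+\begin{cases}
tc-\gamma_*\ln t+2\gamma_*\ln p&\mbox{if }p>0,\\
t\,w\cdot e-3\gamma_*\ln t-2\gamma_*\ln|p|+k_*&\mbox{if }p<0.
\end{cases}
\]
In this region $\gamma=\gamma_*+\cO(r)$, and $\ba\cdot e=3\gamma_*+\cO(r)$ by \eqref{a}. Thus $S^{\rm out}-S^{\rm in}=\cO(t^{-1/3}\ln t)$. Define
\[
S^0:=S^{\rm in}+\chi(t^{1/3}|p|)\,(S^{\rm out}-S^{\rm in})\quad\mbox{for }|p|\le2t^{-1/3},
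\]
and $S^0:=S^{\rm out}$ elsewhere. The added term changes $R$ by $\cO(r^{-2}t^{-1/3}\ln t)$ and $Y$ by $\cO(t^{-4/3}\ln t)$. Since $r^{-2}\le C/m$ and $t^{-1}\le m$, both \eqref{reg} and \eqref{res} are preserved.

Finally, $S^{\rm out}=t\sigma-\Lambda+O(1)$ by \eqref{Lambda}. The same holds for $S^{\rm in}$, because \eqref{Fas} gives
\[
F(\xi)=\tfrac12\max\{\xi,0\}^2+\operatorname{sgn}(\xi)(2\ln r+\ln t)+O(1).\qedhere
\]
\end{proof}

A bounded correction turns $S^0$ into strict upper and lower solutions of the law of motion.

\begin{lemma}\label{lem-Spm}
There are smooth functions $S^\pm=S^0+O(1)$ which satisfy \eqref{reg} and
\begin{equation}\label{gain}
\pm(Y+b\kappa)\ge\kappa^{5/4}/C\quad\mbox{for all large }t .
\end{equation}
\end{lemma}

\begin{proof}
On each gap let $P_0$ solve $P_0+P_0''=-g^{-3/4}$ with zero boundary values. This is possible because the gap is shorter than $\pi$ and $g^{-3/4}\approx\dist(\theta,\partial\Theta)^{-3/2}$. Green's formula and the equation give $|P_0^{(j)}|\le C_j\dist(\theta,\partial\Theta)^{1/2-j}$. Put $P_0=0$ on $\Theta$, and
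\[
P:=\chi(tg)P_0-Mt^{-1/4}.
\]
Then $P$ is smooth and bounded, $P_t=\cO(t^{-5/4})$ and $P+P_{\theta\theta}=\cO(m^{-3/4})$.

Let $\kappa$ be the curvature of $S^0$. We claim that, for large $M$,
\begin{equation}\label{P}
P_t-b\kappa^2(P+P_{\theta\theta})\ge m^{5/4}/C .
\end{equation}
The term $-Mt^{-1/4}$ contributes at least $\frac M4t^{-5/4}$ to the left side. Where $tg\ge2$, the other term contributes $b\kappa^2g^{-3/4}\approx m^{5/4}$. Where $tg\le2$, it contributes $O(t^{-5/4})$, and $m\approx1/t$. This proves \eqref{P}.

Let $S^\pm:=S^0\pm\lambda P$. For small $\lambda>0$ these functions satisfy \eqref{reg}, and their curvatures are $\kappa\mp\lambda\kappa^2(P+P_{\theta\theta})+O(\lambda^2m^{3/2})$. By \eqref{res} and \eqref{P}, the left side of \eqref{gain} is at least
\[
\lambda m^{5/4}/C-C\lambda^2m^{3/2}-Cm\,t^{-1/3}\ln t .
\]
Since $t^{-1/4}\le m^{1/4}\le C$, it suffices to fix $\lambda$ small and then take $t$ large.
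\end{proof}

\subsection{Proof of Theorem \ref{th1}}

We prove the upper bound (sign $+$) and the lower bound (sign $-$) together. Let $S=S^\pm$, with its $R$, $\kappa$ and $Y$. Let $H$ be a large number. Until Step 5, all constants are independent of $H$. By \eqref{reg} and $S\approx t$, we can fix $C_1\ge1$ so that, for $t\ge t_0:=C_1H$,
\begin{equation}\label{t0}
S\ge2H,\qquad\mbox{and}\qquad g\ge1/(C_1H)\ \mbox{ wherever }R\le4H .
\end{equation}
We use the parallel curves $\hat S:=S\mp H$. They have the same $Y$, and $\hat R=R\mp H$, $\hat\kappa=1/\hat R$. With $c_1:=\min b/(2B)$, let
\[
\cT:=\big\{t\ge t_0,\ \hat R\ge H,\ |z|\le\hat R^{1/4}\big\},\qquad\epsilon:=\hat\kappa^{5/6}\kappa^{1/2}+c_1H\hat\kappa^2 .
\]
The condition $\hat R\ge H$ is a restriction only for the sign $+$. The point \eqref{x} and the function $v$ are now formed with $\hat S$.

\medskip
{\bf Step 1.} We check the hypotheses of Lemma \ref{lem-comp}.

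On $\cT$ we have $1/(Ct)\le\hat\kappa\le\min\{1/H,2\kappa\}$ and $r^{-2}\le C/m\le C\hat R$. So \eqref{reg} shows that $\kappa$, $\hat\kappa$ and $\epsilon$ are slowly varying with respect to $\hat\kappa$, with a constant independent of $H$. It also gives $|Y|+|Y_\theta|\le Cm/r\le C\kappa^{1/2}\le C$. Therefore
\[
\hat\kappa+\epsilon\le CH^{-5/6},\qquad\hat\kappa\big(\hat\kappa^{1/2}+|Y|+|Y_\theta|\big)\le C\hat\kappa\kappa^{1/2}\le CH^{-1/6}\epsilon .
\]
Next, $\hat\kappa-\kappa=\pm H\kappa\hat\kappa$ and $\hat\kappa^{5/6}\kappa^{1/2}\le2H^{-1/12}\kappa^{5/4}$. By \eqref{gain},
\[
\pm(Y+b\hat\kappa)\ge\kappa^{5/4}/C+\tfrac12bH\hat\kappa^2\ge B\epsilon
\]
for large $H$. Thus \eqref{cond} holds.

\medskip
{\bf Step 2.} We locate the tube relative to the level sets of
\[
\hat Z(t,x):=\max_\theta\big\{x\cdot e_\theta-\hat S(t,\theta)\big\}.
\]

If $x$ is attached to $(t,\theta,z)$, then, whatever the sign of $\hat R$,
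\begin{equation}\label{id}
x\cdot e_{\theta+h}-\hat S(t,\theta+h)=z\cos h-I(h),
\end{equation}
where $I(h):=\int_0^h\hat R(t,\theta+s)\sin(h-s)\rd s$. In particular $\hat Z(t,x)\ge z$.

{\bf Claim 1} (sign $+$). If $t\ge t_0$, $R(t,\theta)\le4H$ and $|z|\le H^{1/2}$, then $\hat Z(t,x)\ge H/C$.

By \eqref{t0}, $\theta$ lies in a gap, at distance at least $H^{-1/2}/C$ from its ends. Let $|h|$ be a quarter of the length of the shortest gap, with $h$ pointing towards the middle of the gap. Since $R\le C\dist(\cdot,\partial\Theta)^{-2}$ on gaps, the integral of $R$ between $\theta$ and $\theta+h$ is at most $CH^{1/2}$. So \eqref{id} is at least $H(1-\cos h)-CH^{1/2}$, which proves the claim.

{\bf Claim 2} (sign $-$). On $\cT$ we have $\hat Z(t,x)=z$.

By \eqref{id} it suffices to show $I(h)\ge\hat R^{1/4}(1-\cos h)$ for $|h|\le\pi$, where $\hat R=\hat R(t,\theta)$. Here $\hat S\approx t$ is the support function of a convex body, so its boundary point $X=\hat Se+\hat S_\theta e^\perp$ satisfies $|X|\le Ct$. For a small fixed $h_1>0$ and $\pi-h_1\le|h|\le\pi$,
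\[
I(h)=\hat S(t,\theta+h)-X\cdot e_{\theta+h}\ge\hat S(t,\theta+h)+\hat S(t,\theta)-h_1|X|\ge t/C\ge2\hat R^{1/4}.
\]
Now let $|h|\le\pi-h_1$. Since $|\partial_\theta\hat\kappa^{1/2}|\le C$, we have $\hat R(t,\theta+s)\ge\hat R/4$ for $|s|\le s_0:=\hat R^{-1/2}/C$. Hence
\[
I(h)\ge\hat R\,|h|\min\{|h|,s_0\}/C\ge\hat R^{1/2}h^2/C .
\]
As $\hat R\ge H$ is large, the claim follows.

\medskip
{\bf Step 3.} We choose a time shift of $u$ and estimate its tails.

The function $\hat Z$ is $1$-Lipschitz in $x$ and $C$-Lipschitz in $t$. Let $\tilde Z$ be a mollification of it at scale $1$. Fix $M$ with $|\Phi-{\bf 1}_{\{z<0\}}|\le\delta/2$ for $|z|\ge M$. Choose $\alpha>0$ small and $C_2$ large, so that $E:=C_2e^{\mp\alpha\tilde Z}$ satisfies
\[
|E_t-\cD E|\le\nu E,\qquad E\ge\delta\ \mbox{ where }\pm\hat Z\le M+K_* .
\]
At $t=t_0$ we have $\hat R\le CH$, so $\epsilon\ge\hat\kappa/C$. By \eqref{edge}, on $\cT\cap\{t=t_0\}$ we then have $v>0$ for the sign $+$, and $v<1$ for the sign $-$.

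For the sign $+$, let $\tilde u(t,\cdot):=u(t-t_0,\cdot)$ and $V:=\tilde u$. Since $\hat S\ge H$ is large, $\tilde u(t_0,\cdot)=u_0$ vanishes on the tube and on $\{\hat Z\ge0\}$. For the sign $-$, let $\tilde u(t,\cdot):=u(t+T,\cdot)$ and $V:=1-\tilde u$, with $T=T(H)$ large; recall that spreading happens. In both cases we obtain, at $t=t_0$,
\begin{equation}\label{init}
\pm(v-\tilde u)>0\ \mbox{ on }\cT,\qquad V\le\min\{\delta,E\}\ \mbox{ where }\pm\hat Z\ge0 .
\end{equation}

{\bf Claim 3.} If $\pm(v-\tilde u)>0$ on $\cT\cap\{t<t_1\}$, then
\begin{equation}\label{tail}
V\le Ce^{\mp\alpha\hat Z}\quad\mbox{on }[t_0,t_1]\times\R^2 .
\end{equation}

Take $t<t_1$ and $x$ with $M\le\pm\hat Z\le M+K_*$. Let $\theta$ realise the maximum in $\hat Z$. Then $x$ is attached to $(t,\theta,z)$ with $z=\hat Z$. This triple lies in $\cT$; for the sign $+$ we use Claim 1 to see this. Hence $V\le\delta$ on this layer. Since $f_u\le-2\nu$ near $0$ and $1$, both $\delta$ and $E$ (where $E\le\delta$) are upper solutions of the equation satisfied by $V$. The layer is as wide as the range of $J$. So the comparison principle in $\{\pm\hat Z>M+K_*\}$ gives $V\le\min\{\delta,E\}$ there. Elsewhere \eqref{tail} follows from $V\le1$.

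\medskip
{\bf Step 4.} We show that $\pm(v-\tilde u)>0$ on all of $\cT$.

Otherwise there is a first time $t_1$ at which this fails, and $t_1>t_0$ by \eqref{init}. Then \eqref{tail} holds. Consider a point of $\cT$ with $t=t_1$.

Suppose $|z|\ge\hat R^{1/4}/2$. Since $\epsilon\ge\hat\kappa^{4/3}/2$, \eqref{edge} gives $|\Phi+\hat\kappa\Psi-{\bf 1}_{\{z<0\}}|\le\epsilon/2$. If $\pm z<0$, the strict inequality follows from $0\le\tilde u\le1$. If $\pm z>0$, then $\pm\hat Z\ge|z|$ by Step 2. So $V\le Ce^{-\alpha|z|}<\epsilon/2$, and the strict inequality follows again.

Suppose that the sign is $+$ and $R\le4H$. Then $\epsilon\ge c_1\hat\kappa/3$, and \eqref{edge} gives $v\ge\epsilon/2\ge1/(CH)$. By Claim 1 and \eqref{tail}, $\tilde u\le Ce^{-H/C}<v$.

All other points with $t=t_1$ are inner. Lemma \ref{lem-comp} now contradicts the choice of $t_1$.

\medskip
{\bf Step 5.} Conclusion.

Fix $H$. By Step 4, \eqref{tail} holds for all $t\ge t_0$. Let $\Omega_t$ be the convex body with support function $S^0(t,\cdot)$. Its signed distance function is $Z(t,x)=\max_\theta\{x\cdot e_\theta-S^0(t,\theta)\}$. We have $\hat Z=Z+O(1)$, and a fixed time shift changes $Z$ by $O(1)$. Hence
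\begin{equation}\label{final}
u\le Ce^{-\alpha Z},\qquad1-u\le Ce^{\alpha Z}\quad\mbox{for all large }t .
\end{equation}
This is the first assertion of the theorem. Since $S^0\approx t$, it implies
\[
(1-C/t)\,\Omega_t\subset\{u(t,\cdot)\ge\lambda\}\subset(1+C/t)\,\Omega_t .
\]
Now \eqref{123} follows from \eqref{Lambda}. \qed

\begin{remark}\label{rmk}
{\rm Let $\tilde\sigma$ be smooth, with $0<\tilde\sigma<c$ and $\tilde\sigma+\tilde\sigma''>0$. For the sign $-$, Lemma \ref{lem-comp} and Steps 2--4 also apply to $\hat S=t\tilde\sigma$, with $\epsilon$ a small constant and $t_0$ large. This does not use {\bf (W)}. It shows that spreading happens if $u_0=1$ on a large disc, and that the invaded region fills $t\cW$ up to $o(t)$ whenever spreading happens.}
\end{remark}

\subsection{Proof of Theorem \ref{th2}}

{\bf Step 1.} Compactness and \eqref{U}. In case (D1), compactness follows from parabolic estimates. In case (D2), $u_t$ is bounded, and subtracting the equations at $x+h$ and at $x$ gives
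\[
|u(t,x+h)-u(t,x)|\le e^{-(d-\max_{[0,1]}f')t}+C\|J(\cdot+h)-J\|_{L^1}.
\]
So limits $U$ exist, and their translates are again precompact.

By Lemma \ref{lem-S0}, $Z(t,tw-\ba\ln t+y)$ differs by a uniformly bounded amount from the supremum over $\theta$ of
\begin{equation}\label{sup}
y\cdot e-t(\sigma-w\cdot e)+\Lambda-(\ba\cdot e)\ln t .
\end{equation}
On the gap $(\theta_1,\theta_2)$ this equals $y\cdot e+\Lambda_0$. Its supremum there tends to $Z_w(y)+O(1)$ as $t\to\infty$, with $O(1)$ independent of $y$. Outside the gap, at distance $\vartheta$ from the nearer end $\theta_i$, we have $\sigma-w\cdot e\ge\vartheta^2/C$ by Lemma \ref{lem-W}. There \eqref{sup} is at most
\[
|y|-t\vartheta^2/C+C\vartheta\ln t-\gamma(\theta_i)\ln t+C,
\]
which tends to $-\infty$ uniformly in $\vartheta$. Thus \eqref{U} follows from \eqref{final}.

{\bf Step 2.} Monotonicity. Fix $(s,k)$ as in the theorem. For $\tau\ge0$ let $U^\tau(t,x):=U(t+s+\tau,x+k)$ and $y_\tau:=(s+\tau)w-k$. Since $w\cdot e_{\theta_i}=c(\theta_i)$ and the gap is shorter than $\pi$, we have $y_\tau\cdot e\ge\tau\min\sigma$ on the gap. Hence
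\begin{equation}\label{slide}
Z_w(y-y_\tau)\le Z_w(y)-\tau\min\sigma .
\end{equation}
By \eqref{U} and \eqref{slide}, there is a strip $\Sigma=\{|Z_w(x-tw)|\le M\}$ outside which $U\le\delta$ or $U^\tau\ge1-\delta$, for every $\tau\ge0$. For large $\tau$ we also have $U^\tau\ge1-\delta$ on $\Sigma$, and so $U\le U^\tau$ by Lemma \ref{lem-max}.

Let $\tau$ be the least nonnegative number with $U\le U^\tau$, and suppose $\tau>0$. Then $\inf_\Sigma(U^\tau-U)=0$. Indeed, $U_t$ is bounded, so otherwise Lemma \ref{lem-max} would allow a smaller $\tau$. Translate $U$ by points of $\R\times\Z^2$ at bounded distance from a minimising sequence, and pass to a limit $\tilde U$. The strong maximum principle and uniqueness for the Cauchy problem give $\tilde U^\tau\equiv\tilde U$. So $\tilde U(j(s+\tau),jk)$ does not depend on $j\in\Z$. But by \eqref{U} and \eqref{slide}, it tends to $1$ as $j\to+\infty$ and to $0$ as $j\to-\infty$. Hence $\tau=0$.

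In a homogeneous medium we apply this to $(s,sw)$ and $(-s,-sw)$, and obtain $U(t+s,x+sw)=U(t,x)$. \qed

\section{Algebraic shift}

We now prove Theorem \ref{th3}. Since {\bf (W)} fails, some $\theta_0\in\Theta$ is isolated in $\Theta$ or satisfies $\rho(\theta_0)=0$. Let $w$ and $g_w$ be as in Lemma \ref{lem-W}(i), and let $\vartheta:=\theta-\theta_0$. We distinguish two cases.
\begin{itemize}
\item[]{\bf Case 1:} $\theta_0$ is isolated. Put $n=2$ and $l=t^{1/3}$.
\item[]{\bf Case 2:} $\rho(\theta_0)=0$. Put $n=4$ and $l=t^{1/2}$.
\end{itemize}
In both cases $g_w=O(\vartheta^n)$ and $g_w'=O(|\vartheta|^{n-1})$. In Case 2 this uses $g_w\ge0$, which forces $g_w'''(\theta_0)=0$. We write
\[
y=x-tw=y_1e_{\theta_0}+y_2e_{\theta_0}^\perp .
\]

{\bf Step 1.} Bounds given by the planar fronts.

Let $\delta_1>0$ be small. By \eqref{B}, the function $\Phi(x\cdot e-ct-s(t),x,\theta)+\delta_1e^{-\nu t}$ is an upper solution if $s'=B\delta_1e^{-\nu t}$. It lies above $u_0$ for every $\theta$ if $s(0)$ is large. For a large $t_0$ let $\tilde u(t,\cdot):=u(t-t_0/2,\cdot)$. Then, for $t\ge t_0$ and all $\theta$,
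\begin{equation}\label{planar}
\tilde u(t,x)\le\Phi\big(y_1\cos\vartheta+y_2\sin\vartheta-tg_w(\theta)+\tfrac12ct_0-C,x,\theta\big)+e^{-\nu t/2}.
\end{equation}

{\bf Claim.} There is $\eta_0\in(0,1/4)$ such that, for all large $t_0$ and $t\ge t_0$, we have $\tilde u(t,x)\le1/t$ in each of the following situations:
\begin{itemize}
\item[(a)] $t=t_0$ and $|y|\le t_0^{2/3}$;
\item[(b)] $y_1\ge\eta_0t^{1/3}$;
\item[(c)] $|y_1|\le\eta_0t^{1/3}$ and $|y_2|\ge l/4$.
\end{itemize}

It suffices to find $\theta$ for which the first argument of $\Phi$ in \eqref{planar} exceeds $t^{1/4}$. For (a) and (b) take $\theta=\theta_0$. For (c) we take $\vartheta$ with the sign of $y_2$. In Case 1, let $\theta$ be the other end of the gap adjacent to $\theta_0$ on that side. By Lemma \ref{lem-W}(i) and (ii), $g_w(\theta)=0$ and $0<|\vartheta|<\pi$, so any small $\eta_0$ works. In Case 2, let $|\vartheta|=\eta_1t^{-1/6}$. The argument is then at least $(\eta_1/8-C\eta_1^4-\eta_0)t^{1/3}$, and we choose first $\eta_1$ and then $\eta_0$ small.

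\medskip
{\bf Step 2.} A circular arc.

For constants $H\ge1$ and $\eta>0$, let $R:=Ht^{2/3}$ and
\[
S:=t\,w\cdot e+R(1-\cos\vartheta)-2\eta t^{1/3}\cos\vartheta .
\]
Then indeed $S+S_{\theta\theta}=R$. We use the sign $+$, with
\[
\cT:=\big\{t\ge t_0,\ |\vartheta|\le l/R,\ -t^{1/4}\le z\le t^{1/3}\big\},\qquad\epsilon:=\frac{\min b}{2B}\,\kappa .
\]
On $\cT$ we have $g_w\le C(l/R)^n=CH^{1-n}\kappa$, and hence
\[
Y=-g_w+R_t(1-\cos\vartheta)-\tfrac23\eta t^{-2/3}\cos\vartheta\ge-(C/H+\eta H)\kappa .
\]
Fix $H$ large and then $\eta$ small, so that
\[
Y+b\kappa\ge\tfrac12b\kappa\ge B\epsilon\qquad\mbox{and}\qquad1/H+2\eta\le\eta_0/2 .
\]
Also $|Y|+|Y_\theta|\le Ct^{-1/3}$ on $\cT$. So Lemma \ref{lem-comp} applies when $t_0$ is large. By \eqref{edge}, we then have $v\ge\epsilon/2>1/t$ on $\cT$.

\medskip
{\bf Step 3.} Comparison.

The point attached to $(t,\theta,z)\in\cT$ has $y_2=(R+z)\sin\vartheta$ and
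\[
y_1=(R+z)\cos\vartheta-R-2\eta t^{1/3}\ge z-l^2/R-2\eta t^{1/3}\ge z-\tfrac12\eta_0t^{1/3}.
\]
Consequently $\tilde u<v$ in each of the following parts of $\cT$:
\begin{itemize}
\item for $t=t_0$, by (a);
\item for $z\ge t^{1/3}/2$, by (b);
\item for $|\vartheta|\ge l/(2R)$, by (b) or (c);
\item for $z\le-t^{1/4}/2$, because $v>1$ there by \eqref{edge}.
\end{itemize}
All other points are inner. By Lemma \ref{lem-comp} there is no first time of contact, so $\tilde u<v$ on $\cT$.

Every point with $|y|\le\eta t^{1/3}$ is attached to a triple in $\cT$ with $\eta t^{1/3}\le z\le3\eta t^{1/3}$. At such triples $v\to0$ uniformly as $t\to\infty$. Undoing the time shift moves the centre $tw$ by a bounded amount. So the theorem holds with $\eta/2$ in place of $\eta$. \qed

\section{Examples}

To prove Theorem \ref{th4} we perturb the standing front $\phi$ of the balanced equation, which is determined by
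\[
\phi''+\phi(1-\phi)(\phi-\tfrac12)=0,\qquad\phi(-\infty)=1,\quad\phi(0)=\tfrac12,\quad\phi(+\infty)=0 .
\]

{\bf Step 1.} The kernel. Let $\Xi(s):=-\int\phi'(z)[\phi(z-s)-\phi(z)]\rd z$. Its derivative $\int\phi'(z)\phi'(z-s)\rd z$ is even. So $\Xi$ is odd, and $\Xi'''(0)=-\int(\phi'')^2<0$. For small $s>0$,
\[
\int_0^{2\pi}\Xi(s\cos\omega)\cos3\omega\rd\omega=\frac\pi{24}\Xi'''(0)s^3+O(s^5)<0 .
\]
Choose a kernel of the form $J(se_\omega)=j_0(s)-j_1(s)\cos3\omega$, where $0\le j_1\le j_0$ and $j_1\not\equiv0$ is supported in an interval of small positive $s$. Then
\[
\int J(y)\,\Xi(y\cdot e_\theta)\rd y=\beta\cos3\theta\quad\mbox{for some }\beta>0 .
\]
The marginal of $J$ in the direction $e_\theta$ is an affine function of $\cos3\theta$.

{\bf Step 2.} The speeds. For small $d>0$ and $\mu\in[2,9]$, let
\[
\cD u=\Delta u+d(J*u-u),\qquad f(u)=u(1-u)\big(u-\tfrac12+6\beta\mu d\big).
\]
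At $d=0$, the linearisation of \eqref{prof} at $\phi$ is a self-adjoint Fredholm operator in $L^2(\R)$ with kernel $\R\phi'$. The implicit function theorem therefore gives solutions $(\Phi,c)\in(\phi+H^2(\R))\times\R$ with $\Phi(0)=1/2$, which depend smoothly on $(d,\mu,\cos3\theta)$. For small $d$ we have $\Phi'<0$ on a large fixed interval. Then $\Phi'<0$ everywhere, by Lemma \ref{lem-max} and the strong maximum principle. Multiplying \eqref{prof} by $\Phi'$ and integrating, we obtain
\[
c(\theta)=\frac{\beta d}{\int(\phi')^2}\big[\mu+\cos3\theta+O(d)\big]\quad\mbox{in $C^2$, uniformly in }\mu .
\]
So {\bf (F)} holds for small $d$, and $\rho$ is a positive multiple of $\mu-8\cos3\theta+O(d)$.

{\bf Step 3.} The three cases. If $\rho\ge0$ everywhere, then $c$ is a support function and $\Theta$ is the whole circle. For $\mu=9$ we have $\min\rho>0$, which gives (i). For $\mu=2$ we have $\min\rho<0$. Hence $\min\rho=0$ for some $\mu\in(2,9)$, which gives (iii).

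Finally let $\mu=2$. For $|\theta|<\pi/2$ and $s=\cos\theta$,
\[
\frac{2+\cos3\theta}{\cos\theta}=\frac2s+4s^2-3 .
\]
This is strictly convex in $s$, with its minimum at $s^3=1/4$. As a function of $\theta$ it thus has exactly two minimum points. They are nondegenerate, and their modulus lies in $(\pi/6,\pi/3)$. For small $d$ the same is true of the even function $c(\theta)/\cos\theta$. Let $\pm\theta_1$ be its minimum points and $w_1$ its minimum.

The point $w=(w_1,0)$ belongs to $\cW$, and $g_w$ vanishes exactly at $\pm\theta_1$. So $w$ is a corner with gap $(-\theta_1,\theta_1)$. Rotations by $\pm2\pi/3$ give two more gaps, and the three closures are disjoint. Outside these gaps $\cos3\theta<0$, so $\rho>0$ there, and by \eqref{gap} there is no other gap. This proves (ii). \qed

\end{document}
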